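\documentclass{amsart}

\usepackage[a4paper, margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage{hyperref}

\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dA}{\mathbb{A}}
\newcommand{\dD}{\mathbb{D}}
\newcommand{\dG}{\mathbb{G}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
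\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcorollary}[introtheorem]{Corollary}

\title[Families of abeloid varieties]{Families of abeloid varieties: semistable reduction and N\'eron models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a semistable reduction theorem for rigid analytic families of abeloid varieties over an algebraically closed non-Archimedean field of characteristic zero. No polarization is assumed. After a Kummer covering, a family over a punctured polydisc is, near the origin, a quotient $E/M$, where the Raynaud extension $E$ is defined over the full polydisc and the lattice $M$ is meromorphic along the boundary. We deduce Grothendieck's monodromy criterion and the criterion of N\'eron--Ogg--Shafarevich for every prime, including the residue characteristic. Over curves we construct N\'eron models of semistable families. In contrast to the polarized case, their identity components need not be separated, and we identify the obstruction. Finally, we show that families over the affine or projective line are constant, and we describe all families over $\dG_m$ up to Kummer coverings.
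\end{abstract}

\maketitle

\centerline{MSC(2020) 14K15, 14G22, 14D06}

\section{Introduction}

This paper determines how abeloid varieties degenerate in analytic families. Throughout, $K$ is an algebraically closed complete non-Archimedean field of characteristic zero, with residue field $k$ of characteristic $p\geq 0$. An \textit{abeloid family} is a smooth proper commutative rigid group space $A\to S$ with geometrically connected fibers.

A single abeloid variety has a Raynaud uniformization $E/M$, where $E$ is an extension of an abeloid variety with good reduction by a torus and $M$ is a lattice \cite{BL91,Lut16}. Kaib and Werner \cite{KW} recently extended this theorem, and the construction of formal N\'eron models, to affinoid fields of arbitrary rank. Their results therefore describe each fiber of a family over an adic space. We ask what happens along a divisor on which the family is not defined. For abelian schemes, the answer is Grothendieck's semistable reduction theorem \cite[Exp.~IX]{SGA7}.

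For families of complex tori there is no such theorem. Pull back a twistor family of two-dimensional tori over $\dP^1$ along $t\mapsto \exp(1/t)$. The result has trivial monodromy around $t=0$, but its period map has an essential singularity. The complex extension theorems exclude this by means of a polarization. We show that over $K$ no polarization is needed.

Let $\dD$ be the closed unit disc, let $\Delta=\dD^n$ have coordinates $t_1,\dots,t_n$, and put
\[
P=\Delta\setminus\{t_1\cdots t_a=0\}\qquad(1\leq a\leq n).
\]
By \textit{shrinking} we mean pulling back along $t\mapsto \varpi t$ for a pseudo-uniformizer $\varpi$. A \textit{Kummer covering} is the map $P\to P$ which raises $t_1,\dots,t_a$ to some power $N$. A \textit{degeneration datum} consists of the following.
\begin{enumerate}
\item An extension $0\to T\to E\to B\to 0$ over $\Delta$, where $T$ is a split torus with cocharacter lattice $X$. We require it to arise, by pushout of the generic fiber, from an extension of a formal abelian scheme over $K^\circ\langle t_1,\dots,t_n\rangle$ by the formal torus of $T$.
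\item A free abelian group $M$ of the same rank as $X$, and homomorphisms $e\colon M\to E(\Delta)$ and $\nu_1,\dots,\nu_a\colon M\to X$, such that
\[
q(m)=e(m)+\nu_1(m)(t_1)+\dots+\nu_a(m)(t_a)
\]
embeds $M$ as a full lattice in every fiber of $E$ over $P$.
\end{enumerate}
An abeloid family $A\to P$ is \textit{semistable} if, after shrinking, $A\cong E_P/q(M)$ for some degeneration datum. Our main result is the following.

\begin{introtheorem}\label{t:1}
Every abeloid family over $P$ becomes semistable after a Kummer covering.
\end{introtheorem}

The local monodromy group $I=\widehat{\dZ}(1)^a$ acts on the torsion of $A$, see Section~\ref{s:coverings}. This action detects semistability and good reduction.

\begin{introtheorem}\label{t:2}
Let $A\to P$ be an abeloid family and let $\ell$ be any prime, possibly equal to $p$.
\begin{enumerate}
\item The family is semistable if and only if $I$ acts unipotently on $T_\ell A$. In this case $(\gamma-1)(\gamma'-1)=0$ for all $\gamma,\gamma'\in I$.
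\item If $I$ acts trivially on $A[m]$ for some $m\geq 3$, then $A$ is semistable.
\item After shrinking, $A$ extends to an abeloid family over $\Delta$ if and only if $I$ acts trivially on $T_\ell A$.
\end{enumerate}
\end{introtheorem}

Both theorems concern a neighborhood of a $K$-rational boundary point. On a curve these are all the boundary points, so that the results are global. In higher dimension we make no assertion about the other points of the boundary. The hypothesis on the characteristic of $K$ is necessary: in characteristic $p$, twisting the $p$-th power of a constant family by the covering $y^p-y=1/t$ gives a counterexample to Theorem~\ref{t:1}.

Now let $n=1$ and write $\nu=\nu_1$. Applying $-\log|\cdot|$ to the toric part of $e$ at the origin gives a homomorphism $c\colon M\to X_\dR$.

\begin{introtheorem}\label{t:3}
Let $A\to\dD\setminus\{0\}$ be semistable. There is an \'etale sheaf of groups $N$ over $\dD$ extending $A$ which, near the origin, is the quotient of a smooth separated rigid group space by a free action of $M$. It has the following properties.
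\begin{enumerate}
\item For every smooth $Y\to \dD$ with fiber $Y_0$ over the origin, $N(Y)=A(Y\setminus Y_0)$.
\item The special fiber of $N$ is an extension of $\operatorname{coker}\nu$ by a connected group, which is itself an extension of an abeloid variety by a torus.
\item If $\nu$ is injective, then $N$ is a separated rigid space. The fiberwise identity component $N^0$ is a separated rigid space if
\begin{equation}\label{eq:adm}
c(\ker\nu)_\dR\cap \nu(M)_\dR=0.
\end{equation}
If $|K^\times|\cong\dQ$, then \eqref{eq:adm} is also necessary for this.
\end{enumerate}
\end{introtheorem}

The mapping property in (1) holds for all analytic morphisms, with no meromorphy assumption. Condition \eqref{eq:adm} is automatic for polarized families, but it fails in general; see Example~\ref{e:final}. The same example shows that the last case of the following corollary contains non-isotrivial families.

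\begin{introcorollary}\label{c:4}
Every abeloid family over $\dA^1$ or $\dP^1$ is constant. After a Kummer covering, every abeloid family over $\dG_m$ has the form $(E\times\dG_m)/q(M)$, where $E$ is a Raynaud extension over $K$ and $q(m)=e(m)+\nu(m)(t)$ for homomorphisms $e\colon M\to E(K)$ and $\nu\colon M\to X$.
\end{introcorollary}

The closest earlier work is that of Oswal, Shankar and Zhu \cite{OSZ}. They prove Borel's extension theorem for Shimura varieties of abelian type over discretely valued $p$-adic fields. They deduce that a \textit{polarized} abeloid family with level structure over the punctured disc, defined over such a field, extends to a semi-abeloid family \cite[Cor.~1.7]{OSZ}. From them we take the plan of controlling the reduction type by $\ell$-adic monodromy and then lifting to a Rapoport--Zink space. Two of their main tools are not available here. The first is the moduli space of polarized abelian varieties with its compactifications. The second is the $p$-adic Riemann--Hilbert correspondence, which requires a discrete valuation. The latter restriction also applies to the extension theorem of Oswal and Pappas \cite{OP}, who point out that the case of $\mathbb{C}_p$ is left open by their method. For the $p$-adic Hodge theory of abeloid varieties and their families we refer to \cite{Ger,NSZ}.

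We replace the moduli space by the formal N\'eron models of \cite{KW}, which we spread out from points of arbitrary rank to \'etale neighborhoods. These models show that abelian $\ell$-adic monodromy forces the torus rank to be constant, and this yields a uniformization over all of $P$. To extend its good reduction part, we use the embedding of Scholze and Weinstein \cite{SW} of a Rapoport--Zink space at infinite level into a perfectoid open polydisc. The coordinates of this polydisc are bounded, and we show that they converge at the origin.

Section~\ref{s:2} collects conventions and known results. Section~\ref{s:3} passes from geometric points to neighborhoods, and Section~\ref{s:4} constructs the uniformization over $P$. In Section~\ref{s:5} we extend the good reduction part. Section~\ref{s:6} contains the proofs of Theorems~\ref{t:1} and~\ref{t:2} and of Corollary~\ref{c:4}. N\'eron models and examples are treated in Section~\ref{s:7}.

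\section{Background and conventions}\label{s:2}

\subsection{Rigid spaces}
Rigid spaces are adic spaces locally of finite type over $\Spa(K,K^\circ)$. Their $K$-rational points are called classical. We write $\Spa R$ for $\Spa(R,R^\circ)$, and $\cX_\eta$ for the generic fiber of a formal scheme $\cX$. Quotients and exact sequences are formed in sheaves on the big \'etale site. We use three standard facts.
\begin{enumerate}
\item[(R1)] If $R$ is a reduced affinoid algebra, then $R^\circ$ is an admissible $K^\circ$-algebra with reduced special fiber $\widetilde R$. If $\cV$ is affine and smooth over $R^\circ$, then $\cO(\cV)=\cO(\cV_\eta)^\circ$; see \cite[Prop.~3.4.1]{Lut16}.
\item[(R2)] A morphism to a quasi-separated rigid space factors through a given quasi-compact open subspace if it does so on classical points.
\item[(R3)] Let $Y$ be a reduced affinoid space. Bounded functions on $Y\times P$ extend to $Y\times\Delta$ with the same bound. If $Y$ is connected, every unit on $Y\times P$ is a monomial in $t_1^{\pm1},\dots,t_a^{\pm1}$ times a unit on $Y\times\Delta$. Both statements are read off from Laurent expansions.
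\end{enumerate}

\subsection{Geometric points and marked N\'eron models}
A \textit{geometric point} of $S$ over $x\in S$ is a map $\bar x\colon\Spa(C,C^+)\to S$, where $C$ is a completed algebraic closure of the residue field at $x$ and $C^+$ extends its valuation ring. A \textit{neighborhood} of $\bar x$ is an affinoid \'etale neighborhood $S'=\Spa R$. We have $C^+/\varpi=\varinjlim R^\circ/\varpi$.

If $Y\to S$ is quasi-compact and quasi-separated, then $Y_{\bar x}\sim\varprojlim Y_{S'}$ in the sense of \cite[Sections~2.4, 2.5]{Hub}. Hence quasi-compact open subsets of $Y_{\bar x}$, and inclusions between them, descend to a neighborhood. So do morphisms over $Y_{\bar x}$ between the fibers of two quasi-compact separated \'etale $Y$-spaces. If $Y$ is affinoid, then $\varinjlim\cO(Y_{S'})$ has dense image in $\cO(Y_{\bar x})$.

A formal semi-abelian scheme is a smooth commutative formal group scheme whose reduction is semi-abelian. We need the following results of Kaib and Werner.

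\begin{theorem}[{\cite[Rem.~6.4, Prop.~6.5, Thm.~6.7, Cor.~6.8, 6.9]{KW}}]\label{t:KW}
Let $(C,C^+)$ be an algebraically closed affinoid field, and let $A$ be an abeloid variety over it.
\begin{enumerate}
\item There is a formal semi-abelian scheme $\cG$ over $C^+$ such that $\cG_\eta$ is an open subgroup of $A$.
\item Let $\cG,\cG'$ be formal semi-abelian schemes over $C^+$, and let $G$ be a connected separated commutative group space, locally of finite type, which contains $\cG_\eta$ as an open subgroup. Then every homomorphism $\cG'_\eta\to G$ comes from a unique homomorphism $\cG'\to\cG$.
\item Suppose that the group $\cG$ in (1) is an extension of a formal abelian scheme by a formal torus. Let $E$ be the pushout of $\cG_\eta$ to the full torus. Then $\cG_\eta\to A$ extends uniquely to a homomorphism $E\to A$. It is surjective, and its kernel is a full lattice.
\end{enumerate}
\end{theorem}

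The group $\cG$ in (1) is unique by (2), and it is called the marked N\'eron model of $A$. By the \textit{torus rank} of $A$ we mean that of the closed fiber of $\cG$.

\subsection{Coverings of the punctured polydisc}\label{s:coverings}
We write $\pi_1$ for the fundamental group classifying finite \'etale coverings.

\begin{lemma}\label{l:coverings}
\begin{enumerate}
\item Every finite \'etale covering of $P$ becomes trivial after a Kummer covering and shrinking.
\item For $\ell\neq p$, the Kummer coverings identify the maximal pro-$\ell$ quotient of $\pi_1(P)$ with $\dZ_\ell(1)^a$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The covering extends to a finite covering of $\Delta$ by \cite{Lut93} and \cite[Thm.~1.6]{Han}. Apply Abhyankar's lemma to the strictly Henselian regular local ring $\cO_{\Delta,0}$.

(2) The space $P$ is an increasing union of products of closed annuli and discs. These have trivial Picard group \cite{vdP}. A unit on such a product is a constant times a monomial in $t_1^{\pm1},\dots,t_a^{\pm1}$ times a $1$-unit, and $1$-units are $\ell$-th powers. Thus $t_1,\dots,t_a$ form a basis of $H^1(P,\mu_\ell)$. The same holds on each Kummer covering, so the colimit of these groups along the $\ell$-power Kummer tower vanishes. Hence the kernel of the map from the maximal pro-$\ell$ quotient to $\dZ_\ell(1)^a$ has no quotient $\dZ/\ell$, and is trivial.
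\end{proof}

By (1), a finite \'etale covering of $P$ has a finite set of germs of sections at the origin of a sufficiently large Kummer covering. The group $I=\widehat\dZ(1)^a$ acts on this set. For an abeloid family $A\to P$ the groups $A[m]$ are finite \'etale over $P$, and this defines the action in Theorem~\ref{t:2}.

\section{From geometric points to neighborhoods}\label{s:3}

In this section $S$ is a smooth rigid space and $A\to S$ is an abeloid family of relative dimension $g$.

\subsection{Spreading out marked N\'eron models}

\begin{proposition}\label{p:spread}
\begin{enumerate}
\item Every geometric point of $S$ has a neighborhood $\Spa R$ over which $A$ contains the generic fiber of a formal semi-abelian scheme $\cE\to\Spf R^\circ$ as an open subgroup. These subgroups glue to an open subgroup $A^0\subseteq A$.
\item A homomorphism between the generic fibers of two formal semi-abelian schemes over $R^\circ$ is, \'etale locally on $\Spa R$, the generic fiber of a formal homomorphism.
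\end{enumerate}
\end{proposition}
\begin{proof}
Fix a geometric point $\bar x$. We begin with an observation.

$(*)$ \textit{Let $\cX,\cY$ be quasi-compact, separated and smooth over $R^\circ$. If a morphism $\cX_\eta\to\cY_\eta$ is formal over $\bar x$, then it is formal over a neighborhood of $\bar x$.}

Indeed, cover $\cX_{C^+}$ by finitely many affine opens, each mapping into an affine open of $\cY_{C^+}$. These opens descend to a neighborhood, and so do the inclusions on generic fibers. Now apply (R1). Together with Theorem~\ref{t:KW}(2), this proves (2).

For (1), let $\cG$ be the marked N\'eron model of $A_{\bar x}$. Call an affine open $\cV\subseteq\cG$ \textit{good} if it has an \'etale map $z\colon\cV\to\widehat\dA^g_{C^+}$, and if $\cV_\eta$ is the fiber of an affinoid open $V\subseteq A_{S'}$ for some neighborhood $S'$.

We claim that good opens cover $\cG$. Let $\zeta$ be the generic point of the closed fiber. The $\varpi$-adic completion of $\cO_{\cG,\zeta}$ is a valuation ring, given in \'etale coordinates by the Gauss valuation. Let $\xi\in A_{\bar x}$ be the corresponding point. As $\cV$ runs through the affine neighborhoods of $\zeta$, the sets $\cV_\eta$ intersect in the set of generalizations of $\xi$. By compactness they form a basis of neighborhoods of $\xi$.

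Choose an affinoid open $W\subseteq A$ with $\xi\in W_{\bar x}$. Then choose successively $\cV'\ni\zeta$ with $\cV'_\eta\subseteq W_{\bar x}$, a rational subset $W'\ni \xi$ of $W_{\bar x}$ contained in $\cV'_\eta$, and a principal open $\cV\ni\zeta$ of $\cV'$ with \'etale coordinates and $\cV_\eta\subseteq W'$. Then $\cV_\eta$ is rational in $W'$, hence in $W_{\bar x}$. Rational subsets descend, so $\cV$ is good.

Since $A$ is smooth, every point of $\cG(C^+)$ is congruent modulo $\varpi$ to the value of a section of $A$ over a neighborhood. Hence all translates of $\cV$ by points of $\cG(C^+)$ are good. By smoothness and Hensel's lemma, these points are Zariski dense in each fiber of the reduction of $\cG$. As $\cV$ meets every fiber, the translates cover $\cG$. This proves the claim.

Let $\cV$ be good. We may change $z$ modulo $\varpi$. Hence, after shrinking $S'=\Spa R$, we may assume that $z$ comes from an \'etale map $V\to \dD^g_{S'}$. The reduction of $\cV$ modulo $\varpi$ descends to an affine \'etale scheme over $(R^\circ/\varpi)[z]$, again after shrinking $S'$. This lifts uniquely to an affine formal scheme $\cV_R$ which is \'etale over $R^\circ\langle z\rangle$. The spaces $V$ and $(\cV_R)_\eta$ are \'etale over $\dD^g_{S'}$ and have the same fiber over $\bar x$. They are therefore isomorphic over a smaller neighborhood.

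Apply this to a finite good cover of $\cG$. The overlaps descend to affine opens of the $\cV_R$, and by $(*)$ the identifications between them are formal. We obtain a smooth formal scheme $\cE$ over $R^\circ$ with $\cE_{C^+}=\cG$ and an open immersion $\cE_\eta\subseteq A_{S'}$. Over a smaller neighborhood, $\cE$ is separated and $\cE_\eta$ is a subgroup. By $(*)$ the group structure is formal, and by \cite[Lem.~5.2]{KW} we may assume that $\cE$ is semi-abelian.

At every geometric point of $S'$, the group $\cE$ is the marked N\'eron model by Theorem~\ref{t:KW}(2). Hence the subgroups $\cE_\eta$ agree on overlaps.
\end{proof}

We call a pair $(\Spa R,\cE)$ as in (1) a \textit{chart}.

\subsection{Extending formal tori}
Over a field, the following lemma is one of the main steps in L\"utkebohmert's uniformization theorem \cite[Ch.~7]{Lut16}. In characteristic zero it can be proved in families by integrating a differential form.

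\begin{lemma}\label{l:torus}
Every homomorphism $\varphi\colon S\times\{|t|=1\}\to A$ over $S$ extends uniquely to a homomorphism $S\times\dG_m\to A$.
\end{lemma}
\begin{proof}
Uniqueness follows from the identity theorem. We may therefore assume that $S$ is affinoid and that the Lie algebra of $A$ is free. We work with Berkovich spaces. Put $W_\rho=S\times\{\rho^{-1}\leq|t|\leq\rho\}$. The exponential identifies a small open polydisc in the Lie algebra with an open subgroup $U\subseteq A$. Let $\omega$ be the invariant relative form with values in the Lie algebra which equals $d\log$ on $U$.

Let $w\in W_1$. The space $A\times_S(S\times\dG_m)$ is smooth and boundaryless over $S\times \dG_m$, and $\varphi$ defines a point above $w$ with the same completed residue field. Near this point, an \'etale map to affine space is an open immersion \cite[Thm.~3.4.1]{Ber93}. Approximate the coordinates of the point by elements of the local ring at $w$. This gives an $S$-morphism $\psi$ to $A$, defined near $w$ in $S\times\dG_m$, with $(\psi-\varphi)(w)\in U$.

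By compactness we find $\rho>1$, a finite affinoid cover $(V_i)$ of $W_\rho$, and maps $\psi_i\colon V_i\to A$ with the following properties: $\psi_i-\varphi$ maps $V_i\cap W_1$ into $U$, and $\psi_i-\psi_j$ maps $V_i\cap V_j$ into $U$. By Tate's acyclicity theorem,
\[
\log(\psi_i-\psi_j)=h_i-h_j\qquad\text{with } h_i\in\cO(V_i)^g.
\]
The functions $h_i-\log(\psi_i-\varphi)$ glue to some $h\in\cO(W_1)^g$, and
\[
dh=(dh_i-\psi_i^*\omega)+\varphi^*\omega .
\]
The forms in parentheses glue to a form on $W_\rho$. The form $\varphi^*\omega$ is invariant, hence a multiple of $dt/t$ by an element of $\cO(S)^g$. Thus $dh$ extends to $W_\rho$. Since $|j|^{-1}$ grows at most polynomially in the integer $j$, the Laurent series $h$ converges on $W_{\rho'}$ for all $\rho'<\rho$.

On $V_i\cap W_1$ we have $h_i-h=\log(\psi_i-\varphi)$. Hence $\exp(h_i-h)$ is defined on $V_i\cap W_{\rho'}$ if $\rho'>1$ is close to $1$. The maps $\psi_i-\exp(h_i-h)$ glue to an extension of $\varphi$ to $W_{\rho'}$.

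By the identity theorem, $2\varphi(-t)=2\varphi(t)$ on $W_{\rho'}$. So $2\varphi$ descends along $t\mapsto t^2$ to an extension of $\varphi$ to $W_{\rho'^2}$. Iterating, we extend $\varphi$ to $S\times\dG_m$. The extension is a homomorphism by the identity theorem.
\end{proof}

\subsection{Families of constant torus rank}

\begin{proposition}\label{p:cross}
Suppose that all classical fibers of $A$ have the same torus rank $r$. Then there are canonical exact sequences of \'etale sheaves
\[
0\to T\to E\to B\to 0,\qquad 0\to M\to E\to A\to 0 .
\]
\'Etale locally, the first sequence is the pushout of the generic fiber of an extension $\cE$ of a formal abelian scheme by a split formal torus of rank $r$, where $\cE_\eta=A^0$. The sheaf $M$ is locally constant and is a full lattice in every fiber of $E$.
\end{proposition}
\begin{proof}
Let $(\Spa R,\cE)$ be a chart. Every closed point of $\Spec\widetilde R$ lifts to a classical point, so the special fiber of $\cE$ has constant torus rank. It is thus an extension of an abelian scheme by a torus \cite[Cor.~I.2.11]{FC}. By finite presentation and the rigidity of tori, the torus lifts uniquely to a formal torus $\cT\subseteq\cE$. The quotient $\cB=\cE/\cT$ is a formal abelian scheme.

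By Proposition~\ref{p:spread}(2), the groups $\cT_\eta$ glue to a subgroup $T^0\subseteq A^0$. Let $T$ be the full torus with the same cocharacter sheaf $X$, and put
\[
B=A^0/T^0,\qquad E=(T\times A^0)/T^0.
\]
By Lemma~\ref{l:torus}, the inclusion of $A^0$ extends uniquely to a homomorphism $\pi\colon E\to A$. It is \'etale, because it is an isomorphism on Lie algebras. By Theorem~\ref{t:KW}(3) it is surjective, and the geometric fibers of $M=\ker\pi$ are full lattices.

It remains to show that $M$ is locally constant. Over a chart on which $\cT$ is split, $E$ is a rigid space. The map $-\log|\cdot|$ on $T$ extends to a continuous map $\trop$ from the rank one points of $E$ to $X_\dR$, which vanishes on $A^0$. Let $\bar x$ be a geometric point. As $M$ is \'etale, a basis of $M_{\bar x}$ extends to sections $m_1,\dots,m_r$ over a neighborhood $S'$. We may assume that the $\trop(m_j)$ form a basis of $X_\dR$ at every rank one point of $S'$. Let $M'\subseteq M$ be the open subgroup generated by the $m_j$.

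For a large box $\Omega\subseteq X_\dR$, the quasi-compact open $F=\trop^{-1}(\Omega)$ meets every $M'$-orbit over $S'$. The set $(M\cap F)\setminus M'$ is closed in $F$ and has empty fiber over $\bar x$. It is therefore empty over a smaller neighborhood, and there $M=M'$.
\end{proof}

Following \cite{KW}, we call these two sequences the \textit{uniformization cross} of $A$. They give a filtration of $T_\ell A$ with graded pieces
\begin{equation}\label{eq:graded}
X\otimes\dZ_\ell(1),\qquad T_\ell B,\qquad M\otimes\dZ_\ell ,
\end{equation}
and a similar filtration of each $A[m]$.

\section{The uniformization cross over the punctured polydisc}\label{s:4}

Let $\ell\neq p$ be a prime. We show that the hypothesis of Proposition~\ref{p:cross} follows from a condition on the monodromy.

\begin{lemma}\label{l:constant}
Let $A$ be an abeloid family over a connected smooth curve $S$. If $\pi_1(S)$ acts on $T_\ell A$ through an abelian group, then all classical fibers of $A$ have the same torus rank.
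\end{lemma}
\begin{proof}
The images of the connected charts cover $S$, and nonempty open sets contain classical points. So it suffices to show that the special fiber of a chart $(\Spa R,\cE)$ has constant torus rank on each irreducible component of $\Spec\widetilde R$. Let $Y$ be the normalization of such a component, and let $G=\cE_Y$.

The function field $k(Y)$ is the residue field of the valued field $\mathcal H(\xi)$ at a Shilov point $\xi$ of $\Spa R$. The absolute Galois group of $\mathcal H(\xi)$ surjects onto that of $k(Y)$. By Hensel's lemma, $T_\ell G_{k(Y)}$ is a submodule of $T_\ell A$ at $\xi$. Hence the Galois group of $k(Y)$ acts through an abelian group on the Tate module of the abelian part $G'$ of $G_{k(Y)}$. The rational Tate module of $G'$ is semisimple \cite[Cor.~3.4.13]{Del}. Its monodromy group therefore contains no unipotent element other than $1$.

The maximal torus of $G_{k(Y)}$ extends to a subtorus of $G$ \cite[Prop.~I.2.9]{FC}, and the quotient is a semi-abelian model of $G'$. So the inertia group at any point of $Y$ acts unipotently on $T_\ell G'$, and hence trivially. By the classical criterion of N\'eron--Ogg--Shafarevich, this model is an abelian scheme. Thus $G$ has constant torus rank.
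\end{proof}

\begin{proposition}\label{p:crossP}
Let $A\to P$ be an abeloid family such that $\pi_1(P)$ acts on $T_\ell A$ through a pro-$\ell$ group. Then $A$ has a uniformization cross, and $\pi_1(P)$ acts on the modules \eqref{eq:graded} through finite groups.
\end{proposition}
\begin{proof}
By Lemma~\ref{l:coverings}(2), the action factors through $\dZ_\ell(1)^a$. Any two classical points of $P$ are joined by a chain of discs and punctured discs parallel to the coordinate axes. Lemma~\ref{l:constant} shows that the torus rank is constant, and Proposition~\ref{p:cross} gives the cross.

For the second assertion we use a point of higher rank. Let $x\in P$ be the valuation
\[
\sum a_\mu t^\mu\longmapsto\min_\mu\,(-\log|a_\mu|,\mu)\in\dR\times\dZ^n,
\]
for the lexicographic order. Its valuation ring has residue field $k$. Let $\bar x$ be a geometric point over $x$, and let $\Gamma$ be the decomposition group of $C^+$. The $\ell$-power Kummer coverings are totally ramified at $x$. Hence $\Gamma$ surjects onto $\dZ_\ell(1)^a$.

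Lift $\bar x$ to a chart on which $X$ and $M$ are constant. An open subgroup $\Gamma'\subseteq\Gamma$ fixes this lift, so it acts trivially on $X$ and $M$. The group $B[\ell^j](C,C^+)=\cB[\ell^j](C^+)$ injects into $\cB(k)$, and $\Gamma'$ acts trivially on $k$. Thus $\Gamma'$ also acts trivially on $T_\ell B$.
\end{proof}

\section{Extending the good reduction part}\label{s:5}

\subsection{Lifting to a deformation space}
Fix a map $\Lambda\to K^\circ$ lifting the identity of $k$, where $\Lambda=k$ if $p=0$ and $\Lambda=W(k)$ if $p>0$. We attach a formal scheme $\cZ$ over $\Lambda$ to an abelian variety $B_0$ over $k$ of dimension $g$.

If $p=0$, then $\cZ$ is the universal deformation space of $B_0$, the formal spectrum of a power series ring in $g^2$ variables. If $p>0$, then $\cZ$ is the Rapoport--Zink space of $B_0[p^\infty]$, with no additional structure \cite{RZ}. In both cases $\cZ$ carries a universal formal abelian scheme; for $p>0$ this is the Serre--Tate theorem. Let $Z$ be the generic fiber of $\cZ$ over $K$. It is a separated rigid space, and it is an open polydisc if $p=0$.

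By a \textit{$p$-isogeny} we mean an isomorphism if $p=0$, and a homomorphism with $p$ inverted which has an inverse of the same kind if $p>0$. A formal abelian scheme over $R^\circ$, together with a $p$-isogeny from $B_0$ modulo some $\varpi$, is the pullback of the universal one along a canonical map $\Spf R^\circ\to\cZ$. For $p>0$ this uses that quasi-isogenies lift uniquely along nilpotent thickenings.

\begin{proposition}\label{p:lift}
Let $S$ be connected and smooth, and let $B$ be the good reduction part of a uniformization cross over $S$. Suppose that $T_\ell B$ is constant for some $\ell\neq p$. Let $B_0$ be the reduction of a classical fiber. Then $B$ is the pullback of the universal family along a morphism $f\colon S\to Z$.
\end{proposition}
\begin{proof}
Identify $T_\ell B$ with the constant sheaf $T_\ell B_0$. Consider a connected chart with formal abelian scheme $\cB\to\Spf R^\circ$, and put $Y=\Spec\widetilde R$. The $\ell$-power torsion of $\cB$ is finite \'etale with constant generic fiber. It is therefore constant, since $R^\circ$ is integrally closed in $R$.

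Let $Y'$ be the normalization of a component of $Y$. All $\ell$-power torsion points of $\cB_{k(Y')}$ are rational. By the Lang--N\'eron theorem, the Chow trace of $\cB_{k(Y')}$ surjects onto it, and the kernel is infinitesimal \cite{Con}. By \cite[Prop.~I.2.7]{FC}, this map extends to a $p$-isogeny from a constant abelian scheme to $\cB_{Y'}$.

As $S$ is connected, the reductions of any two classical fibers are thus related by a $p$-isogeny which respects the identification of Tate modules. Consequently, over the normalization $Y^{\mathrm n}$ of $Y$ there is a $p$-isogeny $\rho\colon B_0\times Y^{\mathrm n}\to\cB_{Y^{\mathrm n}}$ inducing the given identification.

We claim that $\rho$ descends to $Y$. If $p>0$, multiply it by a power of $p$ to make it a homomorphism. It then defines a $Y$-morphism from $Y^{\mathrm n}$ to $\underline{\mathrm{Hom}}(B_0\times Y,\cB_Y)$, which is separated and unramified over $Y$. The image is finite and unramified over $Y$. It has exactly one $k$-point over each $k$-point of $Y$, because a homomorphism is determined by its effect on $T_\ell$. So the image maps to $Y$ by a surjective closed immersion, which is an isomorphism since $Y$ is reduced. This proves the claim.

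Since $\widetilde R=\varinjlim_\varpi R^\circ/\varpi$, the map $\rho$ lifts to $R^\circ/\varpi$ for some $\varpi$. We obtain a morphism $\Spa R\to Z$. It is canonical, because $\rho$ is determined by the identification of Tate modules. By Proposition~\ref{p:spread}(2), these morphisms and the isomorphisms with the universal family glue.
\end{proof}

\subsection{Extending maps to the deformation space}
Part (2) of the next lemma is a variant of Scholze's perfectoid Hebbarkeitssatz \cite[Section~II.3]{Sch}. We regard profinite \'etale coverings as diamonds and evaluate functions at rank one points.

\begin{lemma}\label{l:bounded}
Assume that $p>0$ and $a=n$. Let $\widetilde P\to P$ be a torsor under a profinite group $\Gamma$, and let $x\in\cO^{\flat+}(\widetilde P)$.
\begin{enumerate}
\item If $|x|<1$ everywhere, then $\sup|x|<1$.
\item Let $0<\delta<\delta'<1$, and suppose that $|\gamma x-x|\leq\delta$ for all $\gamma\in\Gamma$. Then there is $y\in K^\flat$ such that $|x-y|\leq\delta'$ after shrinking $P$.
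\end{enumerate}
\end{lemma}
\begin{proof}
For $\varepsilon\leq1$ in $|K^\times|$, let $W_\varepsilon$ be the affinoid perfectoid space obtained from $\{\varepsilon\leq|t_i|\leq1\text{ for all }i\}$ by adjoining all $p$-power roots of the $t_i$. The elements of $\cO^\flat(W_\varepsilon)$ are convergent series $b=\sum b_\mu t^\mu$ with $\mu\in\dZ[1/p]^n$ and $b_\mu\in K^\flat$. For $\rho\in[\varepsilon,1]^n$, the maximum of $|b|$ on the locus $|t|=\rho$ is $\max_\mu|b_\mu|\rho^\mu$. It is attained at the Gauss point $\xi_\rho$, and its logarithm is convex in $\log\rho$.

(1) Let $u(w)$ be the maximum of $|x|$ on the fiber over $w\in P$, and fix $0<\theta<1$. The pullback of $\widetilde P$ to $W_\varepsilon$ is affinoid perfectoid. Its tilted ring of functions is the completed union of finite \'etale $\cO^\flat(W_\varepsilon)$-algebras. Approximate $x$ within $\theta$ by an element of one of them, and let $b_1,\dots,b_N$ be the coefficients of its characteristic polynomial, in decreasing order of degree after the leading one. Then
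\[
u_\theta:=\max(u,\theta)=\max\bigl(\theta,|b_1|,|b_2|^{1/2},\dots,|b_N|^{1/N}\bigr)\quad\text{on }W_\varepsilon.
\]
Hence $u_\theta(w)\leq u_\theta(\xi_{|t(w)|})$, and $\log u_\theta(\xi_\rho)$ is convex in $\log\rho\in(-\infty,0]^n$. A convex function on a half line which is bounded above attains its maximum at the endpoint. Therefore $u\leq u_\theta(\xi_{(1,\dots,1)})<1$.

(2) Choose $\varpi\in K^\flat$ with $\delta<|\varpi|<\delta'$. The class of $x$ in $\cO^{\flat+}/\varpi$ is invariant, so it descends to $W_\varepsilon$. As $H^1(W_\varepsilon,\cO^{\flat+})$ is almost zero, there is a series $b^\varepsilon\in\cO^\flat(W_\varepsilon)$ with $|x-b^\varepsilon|\leq\delta'$. In particular $|b^\varepsilon|\leq1$, and $|b^{\varepsilon'}-b^\varepsilon|\leq\delta'$ on $W_\varepsilon$ for $\varepsilon'\leq\varepsilon$.

Let $\rho\in[\varepsilon,1]^n$, and suppose that $|b^\varepsilon_\mu|\rho^\mu>\delta'$. Then $|b^{\varepsilon'}_\mu|=|b^\varepsilon_\mu|$ for all $\varepsilon'\leq\varepsilon$. If some $\mu_i$ were negative, this would contradict $|b^{\varepsilon'}|\leq1$ as $\varepsilon'\to0$. So all $\mu_i\geq0$.

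For such exponents, $|b_\mu^\varepsilon-b^1_\mu|\leq\delta'$. Only finitely many $\mu$ satisfy $|b^1_\mu|>\delta'$. Choose $\rho_0>0$ such that $\rho_0^{\mu_1+\dots+\mu_n}\leq\delta'$ for those among them which are nonzero and have nonnegative entries. Then $|b^\varepsilon-b^1_0|\leq\delta'$ wherever $\varepsilon\leq|t_i|\leq\rho_0$ for all $i$. Since $\rho_0$ does not depend on $\varepsilon$, we can take $y=b^1_0$.
\end{proof}

Over discretely valued $p$-adic fields, the following statement is due to \cite{OSZ,OP}.

\begin{proposition}\label{p:RZ}
After shrinking, every morphism $f\colon P\to Z$ extends to $\Delta$. Every morphism $\dP^1\to Z$ is constant.
\end{proposition}
\begin{proof}
For $p=0$ this follows from (R3) and Liouville's theorem. Let $p>0$. As $Z$ is separated, we may assume that $a=n$.

Put $H=B_0[p^\infty]$, $h=2g$ and $\Gamma=\mathrm{GL}_h(\dZ_p)$. Let $Z_\infty\to Z$ be the $\Gamma$-torsor of bases of the Tate module, and let $\widetilde H$ be the generic fiber of the universal cover of $H$. We use the following descriptions.
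\begin{enumerate}
\item[(a)] The space $Z_\infty$ is a $\Gamma$-stable locally closed subspace of $\widetilde H^h$ \cite[Thm.~D]{SW}.
\item[(b)] The sheaf $\widetilde H$ is the sheaf of sections of a vector bundle $\cF$ of rank $h$ and degree $g$ on the Fargues--Fontaine curve. An $h$-tuple lies in $Z_\infty$ if and only if the map $\cO^h\to\cF$ is injective and its cokernel is a vector bundle of rank $g$ on the divisor $\infty$ defined by the untilt \cite[Prop.~3.2.1, 3.2.2]{IW}.
\end{enumerate}
Write $H=H^\circ\times(\dQ_p/\dZ_p)^j$ with $H^\circ$ connected. On a perfectoid pair $(R,R^+)$, the universal cover of $H^\circ$ takes the value $H^\circ(R^{\flat+})$; see \cite[Section~3.1]{SW}. Moreover, $\dQ_p\cong V_p\mu_{p^\infty}$ is a closed subgroup of the universal cover of $\mu_{p^\infty}$. So $\widetilde H$ is a closed subgroup of the sheaf $(R,R^+)\mapsto\Phi(R^{\flat+})$, where $\Phi$ is the formal Lie group $H^\circ\times\mu_{p^\infty}^j$ over $k$.

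Choose coordinates on $\Phi$, and let $\|\cdot\|$ be the maximum of their absolute values on $\Phi^h$. The distance $\|x-x'\|$ is the same whether the difference is taken in $\Phi^h$ or coordinatewise. The group $\Gamma$ acts by isometries. Since multiplication by $p$ factors through Frobenius, $\|px\|\leq\|x\|^p$.

\textit{Step 1: a limit point.} Let $\widetilde P=P\times_ZZ_\infty$, with its map $x\colon\widetilde P\to\Phi^h$. By Lemma~\ref{l:bounded}(1), $\|x\|\leq\delta_0$ for some $0<\delta_0<1$. Put $\delta_m=\delta_0^{p^m}$. If $\gamma\equiv1$ modulo $p^{m+1}$, then $\|\gamma x-x\|\leq\delta_{m+1}$.

By Lemma~\ref{l:coverings}(1), after a Kummer covering and shrinking, $\widetilde P$ reduces to a torsor under this congruence subgroup. Apply Lemma~\ref{l:bounded}(2) to the coordinates of $x$ on the reduced torsor. We obtain $y_m\in\Phi(K^{\flat\circ})^h$ with the following property: for every classical point $s\in P$ sufficiently close to the origin, the $\Gamma$-orbit $x(\widetilde P_s)$ meets the ball of radius $\delta_m$ about $y_m$.

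This property is preserved when $y_m$ is moved by $\Gamma$. We can thus arrange inductively that $\|y_{m+1}-y_m\|\leq\delta_m$. Then the limit $y$ of the $y_m$ has the same property for every $m$. In particular, $y$ is a limit of $K$-points of $Z_\infty$ lying over $f(P)$.

\textit{Step 2: the limit lies in $Z_\infty$.} Fix a section $\vartheta$ of $\det\cF\cong\cO(g)$ with divisor $g\cdot\infty$. By (b), the determinant of the universal map $\cO^h\to\cF$ over $Z_\infty$ is $\vartheta$ times a continuous function with values in $\dQ_p^\times$. The valuation of this function is locally constant and $\Gamma$-invariant. It therefore takes a single value $\kappa$ over the connected space $P$.

The set $p^\kappa\dZ_p^\times\vartheta$ is compact, so it contains $\det y$. Hence $y$ defines an injection $\cO^h\to\cF$ whose cokernel has length $g$ and is supported at $\infty$. The condition of having rank at most $h-g$ at $\infty$ is closed, so it holds for $y$. The cokernel is then isomorphic to $K^g$, and $y\in Z_\infty(K)$ by (b).

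\textit{Step 3: the extension.} Let $V\subseteq Z$ be an affinoid neighborhood of the image of $y$. By (a), its preimage contains all points of $Z_\infty$ in a small ball about $y$. By Step 1, $f$ maps all classical points near the origin into $V$. After shrinking, $f$ factors through $V$ by (R2), and it extends by (R3).

Finally, $\dP^1$ has no nontrivial finite \'etale coverings. So a morphism $\dP^1\to Z$ lifts to $Z_\infty$. The untilts of the coordinates of this lift are functions on $\dP^1$, hence constant.
\end{proof}

\subsection{Extending sections}

\begin{lemma}\label{l:sections}
Let $\cB$ be a formal abelian scheme over $K^\circ\langle t_1,\dots,t_n\rangle$ whose special fiber is a product $B_0\times\dA^n_k$. Let $Y$ be a smooth rigid space. Then every $\Delta$-morphism $\sigma\colon Y\times P\to\cB_\eta$ extends uniquely to $Y\times\Delta$. For $Y=\Spa K$, the extension comes from a formal section.
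\end{lemma}
\begin{proof}
Specialization and projection give a map $\bar\sigma\colon(Y\times P)(K)\to B_0(k)$. The restriction of $\sigma$ to a closed disc or annulus extends to a semistable formal model of it. The special fiber of this model is a connected union of rational curves, so it maps to a point of $B_0$. Hence $\bar\sigma$ is constant on $\{y\}\times P(K)$ for each $y\in Y(K)$.

For an affine open $V_0\subseteq B_0$, let $\cV\subseteq\cB$ be the affine open with special fiber $V_0\times\dA^n_k$. The preimages of the $\cV_\eta$ under $y\mapsto\sigma(y,1,\dots,1)$ cover $Y$. If $Y'$ is an affinoid open in one of them, then $\sigma$ maps $Y'\times P$ into the corresponding $\cV_\eta$ by (R2). Now (R3) and (R1) give the assertions.
\end{proof}

After shrinking, any formal scheme over $K^\circ\langle t_1,\dots,t_n\rangle$ is constant modulo a pseudo-uniformizer. So the hypothesis on the special fiber can always be achieved.

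\section{Semistable reduction}\label{s:6}

\subsection{Construction of the degeneration datum}

\begin{proposition}\label{p:datum}
Let $\ell\neq p$, and let $A\to P$ be an abeloid family such that $\pi_1(P)$ acts on $T_\ell A$ through a pro-$\ell$ group. Suppose that this action is unipotent, or that $\ell$ is odd and $A[\ell]$ is constant. Then $A$ is semistable.
\end{proposition}
\begin{proof}
By Proposition~\ref{p:crossP}, $A$ has a uniformization cross, and the monodromy groups of the modules \eqref{eq:graded} are finite. An automorphism of finite order of a $\dZ_\ell$-lattice is trivial if it is unipotent, or if $\ell$ is odd and it is congruent to $1$ modulo $\ell$. So these modules are constant. The locally constant sheaves $X$ and $M$ embed into their $\ell$-adic completions, hence they are constant as well.

By Propositions~\ref{p:lift} and~\ref{p:RZ}, after shrinking, $B$ is pulled back along a morphism $\Delta\to Z$. After further shrinking, this morphism is formal. Thus $B$ extends to the generic fiber of a formal abelian scheme $\cB$ over $K^\circ\langle t_1,\dots,t_n\rangle$, and we may assume that its special fiber is a product.

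On a small chart, $A^0$ is the generic fiber of an extension of the pullback of $\cB$ by a split formal torus. By the Barsotti--Weil formula, this extension is classified by a homomorphism from the character lattice $X^\vee$ to the sections of the dual $\cB^\vee$. By Proposition~\ref{p:spread}(2), these homomorphisms glue to a map $X^\vee\to\cB^\vee_\eta(P)$. By Lemma~\ref{l:sections}, its values extend to formal sections of $\cB^\vee$. They define an extension of $\cB$ by the formal torus. Extensions of a formal abelian scheme by a formal torus have no nontrivial automorphisms. Hence the associated Raynaud extension over $\Delta$ restricts to $E$ over $P$, and we denote it again by $E$.

Let $m\in M\subseteq E(P)$. Its image in $B(P)$ extends to $\Delta$ by Lemma~\ref{l:sections}. The pullback of the $T$-torsor $E\to B$ along this extension is trivial, because $\Delta$ has trivial Picard group. So $m$ differs from an element of $E(\Delta)$ by an element of $T(P)$. By (R3), we can write uniquely
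\[
m=e(m)+\nu_1(m)(t_1)+\dots+\nu_a(m)(t_a),\qquad e(m)\in E(\Delta),\quad\nu_i(m)\in X.
\]
By uniqueness, $e$ and the $\nu_i$ are homomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}]
Choose an odd prime $\ell\neq p$. By Lemma~\ref{l:coverings}(1), $A[\ell]$ becomes constant after a Kummer covering and shrinking. The monodromy group of $T_\ell A$ is then pro-$\ell$, and Proposition~\ref{p:datum} applies.
\end{proof}

\subsection{The monodromy criteria}
Consider a degeneration datum. After shrinking, $\trop e(m)$ is constant on $\Delta$ for each $m\in M$, since the locus where it takes its value at the origin is open. We denote this value by $c(m)$. At a point with $s_i=-\log|t_i|$, the map $\trop\circ\, q$ is then $c+\sum s_i\nu_i$. This map is invertible over $\dR$ for all $s_i\geq0$.

\begin{proof}[Proof of Theorem~\ref{t:2}]
Suppose first that $A$ is semistable, and let $N\geq1$. Multiplication by $N$ is finite \'etale on $E$. So near the origin $E[N]$ is constant, and $e(m)=Ne'$ for a section $e'$. An $N$-th part of $q(m)$ is given by $e'+\sum\nu_i(m)(t_i^{1/N})$. It follows that, for $\gamma=(\gamma_i)\in I$, the endomorphism $\gamma-1$ is the composition
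\begin{equation}\label{eq:monodromy}
T_\ell A\twoheadrightarrow M\otimes\dZ_\ell\xrightarrow{\ \sum\nu_i\otimes\gamma_i\ }X\otimes\dZ_\ell(1)\hookrightarrow T_\ell A.
\end{equation}
This gives $(\gamma-1)(\gamma'-1)=0$.

Now let $A$ be arbitrary. By Theorem~\ref{t:1}, it is semistable over a Kummer covering with group $G=\mu_N^a$. Consider a degeneration datum there. By Theorem~\ref{t:KW}(2), its restriction to the punctured polydisc is the canonical cross of Proposition~\ref{p:cross}. Hence $G$ acts on $X$, on $M$, and on $B$ over the punctured polydisc.

After shrinking, the formal model of $B$ is constant modulo $\varpi$. By smoothness it is then covered by affine opens of the form $\cY\times\Spf K^\circ\langle t_1,\dots,t_n\rangle$. Lemma~\ref{l:sections} therefore extends the action of $G$ on $B$ over the full polydisc. In particular, $G$ acts on the fiber $B_o$ at the origin. For every $m$, the $I$-module $A[m]$ has a filtration with graded pieces $X\otimes\mu_m$, $B_o[m]$ and $M/mM$, on which $I$ acts through $G$.

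Suppose that $I$ acts unipotently on $T_\ell A$, or trivially on $A[m]$ for some $m\geq3$. In the second case, let $\ell$ be an odd prime dividing $m$ if there is one, and let $\ell=2$ otherwise, so that $4\mid m$. In both cases the finite group $G$ acts trivially on $X\otimes\dZ_\ell$, $T_\ell B_o$ and $M\otimes\dZ_\ell$; in the second case this is Minkowski's lemma. Hence $G$ acts trivially on $X$, $B_o$ and $M$.

It follows that $I$ acts unipotently on $T_{\ell'}A$ for every prime $\ell'$. Take $\ell'\neq p$. Then $I$ acts on $A[\ell']$ through an $\ell'$-group, and by Lemma~\ref{l:coverings}(1) so does $\pi_1(P)$ after shrinking. By Lemma~\ref{l:coverings}(2), the action of $\pi_1(P)$ on $T_{\ell'}A$ factors through the quotient $\dZ_{\ell'}(1)^a$ of $I$. It is thus unipotent, and $A$ is semistable by Proposition~\ref{p:datum}. This proves (1) and (2).

If $I$ acts trivially on $T_\ell A$, then $A$ is semistable, and all $\nu_i$ vanish by \eqref{eq:monodromy}. So $e(M)$ is a full lattice in every fiber over $\Delta$, with constant image $c(M)$ in $X_\dR$. The quotient $E/e(M)$ is an abeloid family extending $A$. Conversely, if $A$ extends, then each $A[\ell^j]$ is constant near the origin.
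\end{proof}

\subsection{Families over rational curves}

\begin{proof}[Proof of Corollary~\ref{c:4}]
Let $S$ be $\dG_m$, $\dA^1$ or $\dP^1$. By \cite{Lut93} and GAGA, the finite \'etale coverings of $S$ are algebraic. So $\pi_1(S)$ is trivial in the last two cases, and it is the local monodromy group at $0$ in the first. Choose an odd prime $\ell\neq p$. After a Kummer covering in the first case, $A[\ell]$ is constant.

By Lemma~\ref{l:constant} and Proposition~\ref{p:cross}, $A$ has a uniformization cross. The sheaves $X$, $M$ and $T_\ell B$ are constant; for $S=\dG_m$ this is seen on the punctured unit disc, as in the proof of Proposition~\ref{p:datum}. The map $S\to Z$ of Proposition~\ref{p:lift} extends to $\dP^1$ and is constant, both by Proposition~\ref{p:RZ}. Hence $B$ is a constant family.

A morphism from $S$ to an abeloid variety with good reduction has constant specialization, by the proof of Lemma~\ref{l:sections}. It thus factors through an affinoid, and is constant by Liouville's theorem. Applying this to the dual of $B$ shows that $E$ is constant. Applying it to $B$ shows that each element of $M$ is a constant section plus an element of $T(S)$. It remains to note that the units on $S$ are $K^\times t^\dZ$ for $S=\dG_m$, and $K^\times$ otherwise.
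\end{proof}

\section{N\'eron models}\label{s:7}

Let $n=1$, put $\dD^*=\dD\setminus\{0\}$, and let $A\to\dD^*$ be semistable. Theorem~\ref{t:3} concerns only a neighborhood of the origin, so we may shrink freely. We assume that $A=E_{\dD^*}/q(M)$, that $\trop\circ\,e=c$ is constant, and that Lemma~\ref{l:sections} applies to $B$.

As in the classical construction of the N\'eron model of $\dG_m$, take a copy $E_\lambda$ of $E$ for each $\lambda\in X$. Glue $E_\lambda$ to $E$ over $\dD^*$ by translation by $\lambda(t)$. The result is a smooth separated group space $N_E\to\dD$ with special fiber $E_o\times X$, where $E_o$ is the fiber of $E$ at the origin.

The section $q(m)$ extends to $N_E$ as the section $e(m)$ of $E_{\nu(m)}$. Since $c$ is injective, $M$ acts freely on $N_E$. We define
\[
N=N_E/M,
\]
and we let $N^0$ be the image in $N$ of the copy of $E$ with index $\lambda=0$.

\begin{proof}[Proof of Theorem~\ref{t:3}]
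(1) Both sides are \'etale sheaves in $Y$, so we may argue locally along $Y_0$. Thus let $Y$ be affinoid and \'etale over $\dD^d\times\dD$. The spaces $Y$ and $Y_0\times\dD$ are \'etale over $\dD^d\times\dD$ and have the same fiber at $t=0$. After shrinking they are isomorphic.

Let $\sigma\colon Y_0\times\dD^*\to A$ be given. On Berkovich spaces, $E_{\dD^*}\to A$ is a topological covering. The space $Y_0\times\dD^*$ deformation retracts onto $Y_0\times(0,1]$ by means of the action of the unit circle; see \cite[Section~6.1]{Ber90}. Hence $\sigma$ lifts to $E$, locally on $Y_0$.

The projection of the lift to $B$ extends to $Y_0\times\dD$ by Lemma~\ref{l:sections}. After localizing on $Y_0$ and shrinking, the pullback of the torsor $E\to B$ is trivial. By (R3), the lift then has the form $\sigma_0+\lambda(t)$, with $\sigma_0\in E(Y_0\times\dD)$ and $\lambda\in X$. It therefore extends to $N_E$. This proves local surjectivity.

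For injectivity, let $Y$ be connected, and suppose that a section of $N_E$ over $Y$ restricts to a section of $M$ over $Y\setminus Y_0$. This open set is connected, so the restriction is some $q(m)$. As $N_E$ is separated, the section equals $q(m)$ on all of $Y$.

(2) The special fiber of $N$ is an extension of $\operatorname{coker}\nu$ by $E_o/e(\ker\nu)$. Choose a subtorus $T'\subseteq T$ whose cocharacters span a complement of $c(\ker\nu)_\dR$ in $X_\dR$. Then $e(\ker\nu)$ maps isomorphically onto a full lattice in $E_o/T'$. So $E_o/e(\ker\nu)$ is an extension of an abeloid variety by $T'$.

(3) For a box $\Omega\subseteq X_\dR$ with vertices in the value group, let $F(\lambda,\Omega)\subseteq E_\lambda$ be the quasi-compact open on which $\trop\in\Omega$. The sets $F(\lambda,\Omega)+q(m)$ and $F(\lambda',\Omega')$ can meet only if they meet over $\dD^*$. In that case
\begin{equation}\label{eq:meet}
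(c+s\nu)(m)\in\Omega'-\Omega+s(\lambda'-\lambda)\qquad\text{for some }s\geq0 .
\end{equation}
If $\nu$ is injective, then $(1+s)(c+s\nu)^{-1}$ is bounded for $s\geq0$. So \eqref{eq:meet} has only finitely many solutions $m$. Moreover, it has only the solution $m=0$ when $\lambda=\lambda'$ and $\Omega=\Omega'$ is small. The sets $F(\lambda,\Omega)$ with small $\Omega$ thus embed into $N$ and form an open cover of it. The equivalence relation defining $N$ is a locally finite union of closed graphs of translations. Hence $N$ is a separated rigid space.

For $N^0$, only the case $\lambda=\lambda'=0$ occurs, and the same argument applies once $(c+s\nu)^{-1}$ is bounded. Assume \eqref{eq:adm}, and write $M=\ker\nu\oplus M'$. Then $X_\dR=c(\ker\nu)_\dR\oplus\nu(M')_\dR$. In suitable bases,
\[
c+s\nu=\begin{pmatrix}1&c'\\0&c''+s\end{pmatrix}
\]
with constant matrices $c'$ and $c''$. The inverse of this matrix is bounded for $s\geq 0$.

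Conversely, suppose that $|K^\times|\cong\dQ$ and that \eqref{eq:adm} fails. Then $c$ is a real multiple of a rational map. Hence there are $m_0\in\ker\nu$, $m\in M$ and $\kappa>0$ with
\begin{equation}\label{eq:relation}
c(m_0)=-\kappa\,\nu(m)\neq0 .
\end{equation}
For $s=j\kappa$ we have $(c+s\nu)(m+jm_0)=c(m)$. So infinitely many of the sections $q(m+jm_0)$ meet $F(0,\Omega)$, for any box $\Omega$ containing $c(m)$. If $N^0$ were separated, the kernel of $E\to N^0$ would be closed, and its intersection with $F(0,\Omega)$ would be quasi-compact. But this intersection is the disjoint union of the open subsets cut out by the sections $q(M)$. This is a contradiction.
\end{proof}

A polarization of $A$ turns $c$ and $\nu$ into symmetric forms on $M_\dR$, with $c$ positive definite. If $c(m_0)=\nu(m)$ and $\nu(m_0)=0$, then $c(m_0,m_0)=\nu(m,m_0)=0$, so $m_0=0$. Thus polarized families satisfy \eqref{eq:adm}, in agreement with \cite[Cor.~1.7]{OSZ}. We close with two families that lie outside the polarized theory.

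\begin{example}\label{e:final}
Let $w\in K$ with $0<|w|<1$, and put $\alpha=-\log|w|$. Consider the following families of abeloid surfaces over $\dG_m$.
\begin{enumerate}
\item The family $A_t=\dG_m^2/\langle(w,t),(t^{-1},w)\rangle$ is not isotrivial and admits no polarization, even near $t=0$. Its N\'eron model over $\dP^1$ is a separated rigid space with fiber $\dG_m^2$ at $0$ and at $\infty$.
\item The family $A_t=\dG_m^2/\langle(w,1),(t,w)\rangle$ consists of extensions of the Tate curve $\dG_m/w^\dZ$ by itself. The identity component of its N\'eron model at $t=0$ is not separated.
\end{enumerate}
\end{example}
\begin{proof}
(1) Here $c+s\nu=\alpha+sJ$, where $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Its determinant $\alpha^2+s^2$ is nonzero and not constant. So the periods form a lattice for all $t$, and the family is not isotrivial. As $\nu$ is an isomorphism, the description of the N\'eron model follows from Theorem~\ref{t:3} and its proof.

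A polarization near $t=0$ would give a matrix $L$ such that $L(\alpha+sJ)$ is symmetric and positive definite for all large $s$. Then $L$ is symmetric, so $LJ$ has trace zero. As $LJ$ is also positive semidefinite, it vanishes. Hence $L=0$, which is absurd.

(2) Here $\det(c+s\nu)=\alpha^2$. Let $m_1,m_2$ be the two generators. Then $\nu(m_1)=0$ and $c(m_1)=\alpha\,\nu(m_2)$. So \eqref{eq:relation} holds with $m_0=-m_1$ and $m=m_2$, and the argument following it applies.
\end{proof}

\begin{thebibliography}{SGA7}

\bibitem[Ber90]{Ber90} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem[Ber93]{Ber93} V.~G. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993), 5--161.

\bibitem[BL91]{BL91} S.~Bosch, W.~L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology 30 (1991), 653--698.

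\bibitem[Con06]{Con} B.~Conrad, \emph{Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem}, Enseign. Math. 52 (2006), 37--108.

\bibitem[Del80]{Del} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[FC90]{FC} G.~Faltings, C.-L.~Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Ger26]{Ger} L.~Gerth, \emph{A Dieudonn\'e theory for analytic $p$-divisible groups and applications to Shimura varieties}, arXiv:2602.05764.

\bibitem[Han20]{Han} D.~Hansen, \emph{Vanishing and comparison theorems in rigid analytic geometry}, Compos. Math. 156 (2020), 299--324.

\bibitem[Hub96]{Hub} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[IW20]{IW} A.~B. Ivanov, J.~Weinstein, \emph{The smooth locus in infinite-level Rapoport--Zink spaces}, Compos. Math. 156 (2020), 1846--1872.

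\bibitem[KW26]{KW} S.~Kaib, A.~Werner, \emph{Abeloid varieties over higher rank valued fields: Raynaud uniformization and N\'eron models}, arXiv:2610.01354.

\bibitem[L\"ut93]{Lut93} W.~L\"utkebohmert, \emph{Riemann's existence problem for a $p$-adic field}, Invent. Math. 111 (1993), 309--330.

\bibitem[L\"ut16]{Lut16} W.~L\"utkebohmert, \emph{Rigid geometry of curves and their Jacobians}, Springer, 2016.

\bibitem[NSZ26]{NSZ} K.-H.~Nguyen-Dang, X.~Shen, H.~Zhao, \emph{Rigid analytic $1$-motives and conjugate uniformization of abeloid varieties}, arXiv:2608.25424.

\bibitem[OP25]{OP} A.~Oswal, G.~Pappas, \emph{$p$-adic Borel extension for local Shimura varieties}, arXiv:2502.14109.

\bibitem[OSZ23]{OSZ} A.~Oswal, A.~N. Shankar, X.~Zhu, \emph{$p$-adic hyperbolicity for moduli spaces of abelian motives}, with an appendix by A.~Patel, arXiv:2310.06104.

\bibitem[vdP82]{vdP} M.~van der Put, \emph{Cohomology on affinoid spaces}, Compos. Math. 45 (1982), 165--198.

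\bibitem[RZ96]{RZ} M.~Rapoport, Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton Univ. Press, 1996.

\bibitem[Sch15]{Sch} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015), 945--1066.

\bibitem[SW13]{SW} P.~Scholze, J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013), 145--237.

\bibitem[SGA7]{SGA7} A.~Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.

\end{thebibliography}

\end{document}
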